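# Real quadratic fields with regulator larger than $(\log D)^{7/2-\eta}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1971 Yamamoto constructed infinitely many real quadratic fields whose regulator satisfies $R(D)\gg(\log D)^3$. We prove unconditionally that, for every $\eta>0$, infinitely many real quadratic fields satisfy $R(D)>(\log D)^{7/2-\eta}$.

## 1. Introduction

Let $D$ be the discriminant of a real quadratic field, with class number $h(D)$, fundamental unit $\varepsilon_D>1$ and regulator $R(D)=\log\varepsilon_D$. By the formula
$$2h(D)R(D)=\sqrt D\,L(1,\chi_D)$$
and Siegel's theorem, Gauss's conjecture that $h(D)=1$ infinitely often requires regulators of size $D^{1/2+o(1)}$. The proved lower bounds are far smaller. It matters here that $D$ is a field discriminant, since large regulators are easy to find in non-maximal orders.

### Previous results

- Yamamoto [Y] proved that $R(D)\gg(\log D)^3$ for infinitely many fields. Reiter [Rei] gave explicit constants.
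- Halter-Koch [HK] claimed the exponent $4$, but his proof is incorrect; see Jacobson–Williams [JW, p. 634] and Patterson [P]. Bernardini [B] recently corrected the underlying criterion, but found no family attaining that exponent.
- For *almost all* discriminants, Diao [Di] proved in October 2026 that the regulator is $\gg(\log D)^{3/2}(\log\log D)^{-1/2}$. This improved the bound $(3-o(1))\log D$ obtained by Reuss [Reu] for Pell's equation.

Patterson's thesis calls Yamamoto's exponent $3$ the current record, and to my knowledge it has remained so. We improve it.

### New results

**Theorem 1.** *For every $\eta>0$ there are infinitely many real quadratic fields, with discriminant $D\equiv1\pmod 8$, such that*
$$R(D)>(\log D)^{7/2-\eta}.$$

The fields come from an explicit family. Fix $0<\delta\le 1/100$. For a positive integer $n$, put
$$\mathcal P=\{p\le n^\delta:\ p\text{ prime},\ p\equiv1 \bmod 28\},\qquad g=1+\prod_{p\in\mathcal P}p^2,\qquad \gamma=\log g .$$

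**Theorem 2.** *For every sufficiently large multiple $n$ of $3$ there is a positive divisor $b$ of $g-1$ such that*
$$\mathbb Q\Big(\sqrt{\big(2g^nb-(g+1)^2\big)\big(2g^nb-(g-1)^2\big)}\Big)$$
*is a real quadratic field whose discriminant satisfies $D\equiv1\pmod 8$, $\log D\le 3n\gamma$ and*
$$R(D)\ge \frac{n^{3/2}(\log D)^2}{192\,\gamma^6}.$$

No assumption is made about square factors of the radicand.

**Corollary 3.** *For every $\eta>0$ there are infinitely many squarefree $D\equiv1\pmod 8$ such that the continued fraction of $\sqrt D$ has period longer than $(\log D)^{5/2-\eta}$, and*
$$h(D)\le \frac{\sqrt D\,L(1,\chi_D)}{(\log D)^{7/2-\eta}}\ll\frac{\sqrt D}{(\log D)^{5/2-\eta}}.$$

Each bound improves the corresponding consequence of Yamamoto's theorem by a factor $(\log D)^{1/2-\eta}$. We do not reach the exponent $4$, and the conjectured power of $D$ remains far away.

### The method

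Our radicands have the shape of the "kreepers" in [P], with Yamamoto's extra factor inserted (here the factor $2$). Each field contains an explicit element $\theta$ of norm $1$ that is a unit away from $2$, has valuations $\pm1$ above $2$, and satisfies $\log\theta\ge n^2$.

The divisor $b$ is the parameter called $r$ in [P]. Varying it preserves these properties. We therefore obtain many fields indexed by a parameter of very small height, and we treat them simultaneously.

Let $z$ be a fixed power of the fundamental unit. Dividing $z^k$ by a suitable power of $\theta$ moves almost all of its size to the primes above $2$. There the family is given by a rapidly convergent power series in $b$, so this size can be cancelled cheaply for all $b$ at once. If the regulators are small, congruences at the ramified primes then force many of the units onto a single algebraic curve (Section 3). A zero estimate shows that this is impossible (Sections 4 and 5).

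The use of congruences and of power series expansions of square roots is inspired by [BCZ] and [CZ], although we do not use the Subspace Theorem. Our gain of $(\log D)^{1/2}$ is analogous to the one Diao obtains at the real place by the determinant method. His theorem gives no information on our family, which is far sparser than his exceptional set and has units beyond his range.

### Conventions

Throughout, $n$ is a multiple of $3$ and is large in terms of all fixed parameters. By the prime number theorem modulo $28$,
$$|\mathcal P|\asymp n^\delta/\log n,\qquad \gamma\asymp n^\delta .$$
In particular $\log n\le\gamma\le n^{1/10}$. Also $g\equiv2\pmod{28}$, so $g$ is even and has an odd prime factor. The letter $b$ denotes a positive divisor of $g-1$. Thus $b\equiv1\pmod{28}$.

The *size* of a polynomial over $\mathbb Z$ is the larger of its total degree and the logarithm of the sum of the absolute values of its coefficients. Start from polynomials of size at most $L\ge2$ in a bounded number of variables. A bounded number of sums, products, substitutions, derivatives, resultants and passages to a factor then produces polynomials of size $L^{O(1)}$. For factors this is Gelfond's lemma [BG, §1.6].

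## 2. The family

Put $A=2g^n$. In the rational function field $\mathbb Q(V)$, let a bar denote the involution $V\mapsto1/V$, and define
$$x=1+gV,\qquad B=\frac{x\bar x}{A},\qquad W=x-\bar x,\qquad \theta=V^n\,\frac{x}{\bar x}.$$
The fixed field of the involution is $\mathbb Q(B)$. Direct calculation gives
$$x^2-(AB+1-g^2)\,x+AB=0, \tag{1}$$
$$g(V+V^{-1})=AB-g^2-1,\qquad W^2=\Delta(B), \tag{2}$$
where
$$\Delta(B)=(AB-g^2-1)^2-4g^2=\big(AB-(g+1)^2\big)\big(AB-(g-1)^2\big).$$

For $b\mid g-1$, the integer $\Delta(b)$ lies strictly between $(Ab-g^2-2)^2$ and $(Ab-g^2-1)^2$. Hence $K_b=\mathbb Q(\sqrt{\Delta(b)})$ is a real quadratic field. Let $D_b$ be its discriminant.

Let $v_b>1$ be the solution of $B(v_b)=b$, and write $x_b,w_b,\theta_b$ for the values of $x,W,\theta$ at $v_b$. These lie in $K_b$, and the bar specializes to Galois conjugation. By (1), $x_b$ is an algebraic integer of discriminant $\Delta(b)$, so $D_b\mid\Delta(b)$.

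We have $Ab\le g^{n+2}$, $\;g^{n-2}\le v_b<x_b$ and $1<\bar x_b<x_b<Ab$. Therefore
$$\log\Delta(b)\le3n\gamma,\qquad n^2\le\log\theta_b\le n^3. \tag{3}$$

**Lemma 4.** *Every prime $p\mid g$ splits in $K_b$, and $v_b$ has nonzero valuation at the primes above $p$. Exactly one prime $\mathfrak q$ above $2$ divides $x_b$, and*
$$(\theta_b)=\mathfrak q\,\bar{\mathfrak q}^{-1}.$$

*Proof.* Let $p\nmid g$. The elements $v_b$ and $x_b/\bar x_b$ have norm $1$, and their traces are
$$\frac{Ab-g^2-1}{g}\qquad\text{and}\qquad\frac{(Ab+1-g^2)^2}{Ab}-2 .$$
Both traces are $p$-integral, because $p\nmid A$ and $b\mid g^2-1$. So both elements, and hence $\theta_b$, are units above $p$.

Let $p\mid g$. Modulo $p$, equation (1) becomes $x(x-1)=0$. Thus $p$ splits as $\mathfrak p\bar{\mathfrak p}$, with $x_b\equiv0$ and $\bar x_b\equiv1\pmod{\mathfrak p}$. It follows that
$$\operatorname{ord}_{\mathfrak p}x_b=\operatorname{ord}_p(Ab)=\operatorname{ord}_p2+n\operatorname{ord}_pg .$$
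Since $gv_b=x_b-1$ is a unit at $\mathfrak p$, we have $\operatorname{ord}_{\mathfrak p}v_b=-\operatorname{ord}_pg$. Hence $\operatorname{ord}_{\mathfrak p}\theta_b=\operatorname{ord}_p2$. Both $v_b$ and $\theta_b$ have norm $1$, so their valuations at $\bar{\mathfrak p}$ are the negatives of these. ∎

In particular $D_b\equiv1\pmod8$, and $D_b$ is squarefree and coprime to $g$.

Let $m_b$ be the product of the primes that divide $7D_b$ but not $g(g-1)$. Define
$$z_b=\varepsilon_{D_b}^{48},\qquad \alpha_b=\frac{\log z_b}{\log\theta_b},\qquad \lambda_b=\lfloor\log m_b\rfloor .$$
The prime $7$ is included only to ensure that $\lambda_b\ge1$.

**Lemma 5.** *We have $1\le\lambda_b\le3n\gamma$ and $\log D_b\le2\gamma\lambda_b$. At every prime ideal $\mathfrak p\mid m_b$, the elements $v_b$ and $x_b$ are units, and*
$$v_b\equiv\pm1,\qquad z_b\equiv1\pmod{\mathfrak p}.$$

*Proof.* Since $g\equiv2\pmod 7$, we have $7\mid m_b$. Since $3\mid n$, we have $Ab\equiv2\equiv(g+1)^2\pmod7$, so $7\mid\Delta(b)$. Thus $m_b\mid\Delta(b)$, and (3) gives $1\le\lambda_b\le3n\gamma$. Also $D_b\mid m_b(g-1)$, so
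$$\log D_b\le\lambda_b+1+\gamma\le2\gamma\lambda_b .$$

Let $\mathfrak p\mid m_b$. The algebraic integer $x_b$ has norm $Ab$, so it is a unit at $\mathfrak p$. So is $v_b$, by the proof of Lemma 4. The identity $g^2(v_b-v_b^{-1})^2=\Delta(b)$ now gives $v_b\equiv\pm1$.

Write $\varepsilon=\varepsilon_{D_b}$. If $\mathfrak p$ is ramified, then $\varepsilon^2\equiv\varepsilon\bar\varepsilon=\pm1\pmod{\mathfrak p}$. Otherwise $\mathfrak p\mid7$, and the residue field has $7$ or $49$ elements. In both cases $\varepsilon^{48}\equiv1$. ∎

## 3. Small regulators force an algebraic relation

**Proposition 6.** *Let $\lambda$ be an integer with $1\le\lambda\le3n\gamma$, and let*
$$0\le\alpha\le\lambda^2n^{-1/2}\gamma^{-4}.$$
*There is a nonzero polynomial in $\mathbb Z[V,Z]$, of size at most $n^8$, that vanishes at $(v_b,z_b)$ for every $b\mid g-1$ satisfying*
$$\lambda_b=\lambda,\qquad|\alpha_b-\alpha|\le n^{-6}. \tag{4}$$

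*Proof.* All implied constants in this proof are absolute. Put
$$r=n^4,\qquad M=\Big\lceil\frac{r\lambda}{\gamma^2}\Big\rceil,\qquad N=\Big\lceil\frac{rn\gamma^2}{\lambda}\Big\rceil,\qquad i_k=\lfloor k\alpha\rfloor,\qquad I=i_N .$$
The quantities inside both ceilings exceed $1$. It follows that
$$n^3\le M\le n^5,\qquad N\le n^6,\qquad r\le Mn,\qquad r^2n\le MN, \tag{5}$$
$$I\le2M\sqrt n,\qquad M\gamma\le 2r\lambda/\gamma. \tag{6}$$

We seek integers $c_{k,a,e}$, not all zero, indexed by $1\le k\le N$, $\;0\le a<M$ and $e\in\{0,1\}$. They define
$$\psi_k(V)=\sum_{a,e}c_{k,a,e}B^ax^e,\qquad \Phi(V,Z)=\sum_{k=1}^N2^{-i_k}\,\psi_k(V)\,\theta(V)^{-i_k}Z^k .$$
We impose two sets of linear conditions on them.

**Step 1: conditions at $2$.** Since $1-g^2$ is odd, Hensel's lemma gives a series $f(U)\in U\,\mathbb Z_2[[U]]$ with
$$f^2-(U+1-g^2)f+U=0 .$$
For each $b$, the value $f(Ab)$ is the even $2$-adic root of (1) with $B=b$. It is therefore the image of $x_b$ in the completion $(K_b)_{\mathfrak q}=\mathbb Q_2$. We require
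$$\sum_{a,e}c_{k,a,e}\,T^af(AT)^e\in2^{2i_k}\,\mathbb Z_2[[T]]\qquad(1\le k\le N). \tag{A}$$
This implies $\mathfrak q^{2i_k}\mid\psi_k(v_b)$ for every $b$.

For $j\ge M$, the coefficient of $T^j$ in (A) is automatically divisible by $A^{j-M+1}$, and hence by $2^{n(j-M+1)}$. So for each $k$, condition (A) consists of at most $M+2I/n$ congruences modulo $2^{2i_k}$. By (6), the left sides of all these congruences together take at most
$$\prod_k2^{2i_k(M+2I/n)}\le2^{16M^2N}\prod_k2^{2Mi_k} \tag{7}$$
tuples of residues.

**Step 2: conditions at the ramification points.** For $\sigma=\pm1$ and $0\le l,j<r$, we require that
$$\text{the Taylor coefficient of }(V-\sigma)^l(Z-1)^j\text{ in }\Phi\text{ is zero.} \tag{B}$$
These are $2r^2$ linear equations. To bound their coefficients, write
$$B^ax^e\theta^{-i}=A^{-a}\,V^{-a-(n+1)i}\,(1+gV)^{a+e-i}\,(V+g)^{a+i}. \tag{8}$$

For a linear polynomial $\mathcal L$ and $s\in\mathbb Z$, the coefficient of $(V-\sigma)^l$ in $\mathcal L^s$ is
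$$\binom sl(\mathcal L')^l\,\mathcal L(\sigma)^{s-l}.$$
All binomial coefficients that occur, including those from $Z^k$, have absolute value at most $n^{8r}$. For $\mathcal L=V$ the remaining factor is $\pm1$. For the other two linear factors in (8), we have $|s|\le M+I$.

The integer $2^IA^M(g^2-1)^{I+r}$ is a common denominator. After multiplication by it, the equations (B) have integer coefficients. By (5) and (6), these have absolute value at most $\exp O(Mn\gamma)$.

**Step 3: the box principle.** Let $H$ be a positive integer. The number of tuples with $0\le c_{k,a,e}<2^{i_k}H$ is
$$H^{2MN}\prod_k2^{2Mi_k}. \tag{9}$$
On these tuples, each linear form in (B) takes at most $H\exp O(Mn\gamma)$ values. Since $r^2n\le MN$, the $2r^2$ forms jointly take at most
$$H^{MN}\exp O(M^2N\gamma) \tag{10}$$
values.

For a suitable $H$ with $\log H=O(M\gamma)$, the number (9) exceeds the product of (7) and (10). Subtracting two tuples with the same residues and values gives a nonzero solution of (A) and (B) with
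$$|c_{k,a,e}|\le2^{i_k}\exp O(M\gamma). \tag{11}$$
The functions $B^ax^e$ are linearly independent over $\mathbb Q$, because $x\notin\mathbb Q(B)$. Hence $\Phi\ne0$.

**Step 4: vanishing.** Let $b$ satisfy (4), and put $\beta=\Phi(v_b,z_b)\in K_b$.

*The number $\beta$ is an algebraic integer.* By Lemma 4, each term of $\beta$ is integral at the odd primes. The $k$-th term has valuation at least $-i_k+2i_k-i_k=0$ at $\mathfrak q$, and at least $-i_k+0+i_k=0$ at $\bar{\mathfrak q}$.

*Its norm is divisible by $m_b^r$.* Let $\mathfrak p$ lie above a prime $p\mid m_b$. By Lemma 5, $v_b\equiv\sigma\pmod{\mathfrak p}$ for some $\sigma=\pm1$, and $1+g\sigma\equiv x_b$ is a unit at $\mathfrak p$. So (8) shows that the Taylor series of $\Phi$ at $(\sigma,1)$ has $p$-integral coefficients and converges $\mathfrak p$-adically to $\beta$ at $(v_b,z_b)$. Both $v_b-\sigma$ and $z_b-1$ have positive valuation at $\mathfrak p$. Condition (B) therefore gives $\beta\in\mathfrak p^r$, and so $p^r\mid\beta\bar\beta$.

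*Its norm is small.* By (3), (4) and (5),
$$\big|\log(z_b^k\theta_b^{-i_k})\big|=|k\alpha_b-i_k|\log\theta_b\le2n^3\le2M .$$
The conjugate of $z_b^k\theta_b^{-i_k}$ is its reciprocal. By (11), and since $b<g$ and $1<\bar x_b<x_b<g^{n+2}$, both conjugates of $2^{-i_k}\psi_k(v_b)$ have absolute value at most $\exp O(M\gamma)$. Using (6) and $\gamma\to\infty$, we obtain
$$|\beta\bar\beta|\le\exp O(r\lambda/\gamma)<e^{r\lambda}\le m_b^r .$$

These three facts give $\beta=0$.

Finally, multiply $\Phi$ by $2^IA^MV^{M+(n+1)I}(1+gV)^I$. By (5), (6), (8) and (11), the result is a nonzero polynomial over $\mathbb Z$ of size at most $n^8$. ∎

## 4. Two counting lemmas

We must now show that no polynomial of moderate size vanishes at many of the points $(v_b,z_b)$. We measure sets of divisors $b$ as follows.

Let $J$ be a large fixed integer and put $Y=n^{\delta J}$. Choose $s$ uniformly among the products of subsets of $\mathcal P$. Independently, choose $t$ uniformly among the products of $J$ distinct primes of $\mathcal P$. Then $b=st$ is a random divisor of $g-1$. We use two properties.

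- **(P1)** Each value of $b$ has probability at most $2^{-|\mathcal P|}$. This follows by conditioning on $t$.
- **(P2)** We have $t\le Y$, and each value of $t$ has probability at most $\binom{|\mathcal P|}{J}^{-1}\ll(\log n)^J/Y$.

The first lemma is a uniform form of Hilbert's irreducibility theorem. Bounds of this type are due to Walkowiak [W]. For completeness we give a proof, by Heath-Brown's $p$-adic determinant method [HB].

**Lemma 7.** *Let $G\in\mathbb Z[T,U]$ be irreducible over $\mathbb Q$, with $\deg_UG\ge2$ and size at most $L$. Suppose $2\le\log Y\le L$. Then $G(t,U)$ has a rational root for at most $L^{O(1)}Y^{1/2}$ integers $t\in[1,Y]$. The implied constant is absolute.*

*Proof.* Let $d=\deg_UG$, and let $a(T)$ be the coefficient of $U^d$. Discard the roots of $a$ and replace $G$ by $a^{d-1}G(T,U/a)$. We may thus assume that $G$ is monic in $U$ and has size $L^{O(1)}$. We then have to count integer zeros $(t,u)$, and these satisfy $|u|\le e^{L_1}$ for an integer $L_1=L^{O(1)}$.

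By Bézout's theorem, at most $L^{O(1)}$ zeros satisfy $\partial_UG=0$. At each other zero, the nonzero integer $\partial_UG(t,u)$ has fewer than $L_2=L^{O(1)}$ prime factors. So it is not divisible by at least one of the first $L_2$ primes exceeding $4Y^{1/2}$.

Each such prime $p$ is at most $L^{O(1)}Y^{1/2}$, and $G$ has at most $dp$ zeros modulo $p$. It therefore suffices to show that a residue class modulo $p$ on which $\partial_UG\not\equiv0$ contains at most $L^{O(1)}$ of our zeros.

Let $(t_0,u_0)$ be one zero in the class. By Hensel's lemma there is $\phi\in\mathbb Z_p[[T]]$ such that $u=\phi(t-t_0)$ for all zeros in the class. Put $k=L_1+2$. Evaluate the $2k$ monomials $T^iU^e$, with $0\le i<k$ and $e\in\{0,1\}$, at any $2k$ zeros in the class, and take the determinant.

Expand each row in powers of $t-t_0$. Terms using the same power in two rows vanish, so the determinant is divisible by
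$$p^{0+1+\dots+(2k-1)}=p^{k(2k-1)}.$$
Its absolute value is at most $(2k)^{2k}Y^{k(k-1)}e^{kL_1}$. This is smaller than $p^{k(2k-1)}$, because $p>4Y^{1/2}$ and $(2k)^2e^{L_1}<4^{2k-1}$. So all these determinants vanish.

Consequently all zeros in the class lie on a curve $G_0(T)+G_1(T)U=0$ of degree at most $k$. This curve has no component in common with $G=0$, since $G$ is irreducible and $d\ge2$. Bézout's theorem finishes the proof. ∎

**Lemma 8.** *Fix $C\ge1$, and let $J$ be sufficiently large in terms of $C$ and $\delta$. Let $F_1,F_2\in\mathbb Z[B]$ have size at most $n^C$, and suppose that $F_1/F_2$ has a pole at some $\xi\in\overline{\mathbb Q}^{\times}$. Then, for $n$ large in terms of $C,\delta,J$,*
$$\Pr\big(F_2(b)\ne0\text{ and }F_1(b)/F_2(b)\in\mathbb Z\big)\le n^{-C}.$$

*Proof.* Cancel the common factors of $F_1$ and $F_2$. If $b$ lies in the event, then $F_2(b)$ divides the nonzero resultant of $F_1$ and $F_2$. Let $\Sigma$ be the set of primes dividing this resultant or the leading coefficient of $F_2$.

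There is $C'=O(C)$ such that $|\Sigma|$ and $d=[\mathbb Q(\xi):\mathbb Q]$ are at most $L=n^{C'}$. Put
$$K=L^2n^{C+1},\qquad k=\lceil(C+C'+1)/\delta\rceil,$$
and take $J$ so large that $Y\ge K^k$.

**Step 1: a height is usually large.** Let $\operatorname{ht}$ denote the absolute logarithmic Weil height, and suppose that
$$\operatorname{ht}(1-b/\xi)\le|\mathcal P|/20. \tag{12}$$
Any two such values $b,b'$ satisfy $\operatorname{ht}(b/b')\le|\mathcal P|/10+2\log2$. So there are at most $16e^{|\mathcal P|/5}$ of them. By (P1), the probability of (12) is smaller than any fixed power of $1/n$. We discard these $b$.

**Step 2: the height is carried by $\Sigma\cup\{\infty\}$.** For each place $p\le\infty$ of $\mathbb Q$, let $\xi_{p,1},\dots,\xi_{p,d}$ be the conjugates of $\xi$ in $\overline{\mathbb Q}_p$, and put
$$\ell_{p,j}(b)=\log^+\frac1{|1-b/\xi_{p,j}|_p}.$$
For $b$ in the event we have $b\neq\xi$, and
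$$\operatorname{ht}(1-b/\xi)=\frac1d\sum_{j=1}^d\sum_{p\le\infty}\ell_{p,j}(b).$$

Let $p\notin\Sigma$ be finite. All roots of $F_2$ are $p$-integral and $F_2(b)$ is a $p$-adic unit, so $|b-\xi_{p,j}|_p=1$ and $\ell_{p,j}(b)=0$. Hence every remaining $b=st$ in the event satisfies, for some $j$,
$$\sum_{p\in\Sigma\cup\{\infty\}}\ell_{p,j}(st)>|\mathcal P|/20. \tag{13}$$

**Step 3: (13) is rare.** Fix $j$ and $s$. We count all integers $t\in[1,Y]$ satisfying (13).

Any two integers $t\in[1,Y]$ with $\ell_{\infty,j}(st)>\log K$ differ by at most $4Y/K$. We discard these $O(Y/K)$ integers.

For a prime power $p^e$ with $e\ge1$, put
$$\Omega(p^e)=\{t:\ \ell_{p,j}(st)>(e-1)\log p\}.$$
If $t,t'\in\Omega(p^e)$, then $|t/t'-1|_p<p^{-(e-1)}$. As $t/t'$ is rational, this gives $t\equiv t'\pmod{p^e}$. So $\Omega(p^e)$ lies in a single residue class modulo $p^e$.

For each $p\in\Sigma$, discard $\Omega(p^e)$ for the least $e$ with $p^e>K$. This removes $O(LY/K)$ integers in total.

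The sets $\Omega(p^e)$ decrease with $e$, and $\log K\le|\mathcal P|/40$. So every remaining solution of (13) satisfies
$$S(t):=\sum_{q\le K}\Lambda(q)\,\mathbf 1_{\Omega(q)}(t)\ge|\mathcal P|/40,$$
where $q$ runs over prime powers and $\Lambda$ is the von Mangoldt function. Since $K^k\le Y$,
$$\sum_{t\le Y}S(t)^k\le2Y\sum_{q_1,\dots,q_k\le K}\frac{\Lambda(q_1)\cdots\Lambda(q_k)}{\operatorname{lcm}(q_1,\dots,q_k)}\ll_kY(\log K)^k .$$
For the last inequality, partition the indices according to the prime underlying $q_i$. A block of $a$ indices contributes at most
$$\sum_{p\le K}\sum_{e\ge1}e^a(\log p)^ap^{-e}\ll_a(\log K)^a .$$

By Markov's inequality, the number of solutions of (13) is therefore
$$\ll Y\big(L/K+(\log n)^{2k}n^{-\delta k}\big).$$
Apply (P2), sum over the at most $L$ values of $j$, and average over $s$. The resulting probability is $\ll(\log n)^{J+2k}n^{-C-1}$, which proves the lemma. ∎

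## 5. The zero estimate

**Proposition 9.** *Let $J$ be sufficiently large in terms of $\delta$. For large $n$, every nonzero $\Phi\in\mathbb Z[V,Z]$ of size at most $n^8$ satisfies*
$$\Pr\big(\Phi(v_b,z_b)=0\big)\le n^{-10}.$$

*Proof.* Since $\bar z_b=1/z_b$ and $\bar w_b=-w_b$, the number
$$\rho_b=w_b\,\frac{z_b+1}{z_b-1}$$
is rational, and $z_b=(\rho_b+w_b)/(\rho_b-w_b)$.

By (2), $V=(AB-g^2-1+W)/(2g)$. Let $d=\deg\Phi$. Using $W^2=\Delta(B)$, we can write
$$(2g)^d(U-W)^d\,\Phi\Big(V,\frac{U+W}{U-W}\Big)=\Phi_0(B,U)+W\,\Phi_1(B,U),$$
where $\Phi_0,\Phi_1\in\mathbb Z[B,U]$ have size $n^{O(1)}$. They are not both zero, because the substitution for $Z$ is invertible over $\mathbb Q(V)$. If $\Phi(v_b,z_b)=0$, then both vanish at $(b,\rho_b)$, because $w_b$ is irrational.

Factor a nonzero $\Phi_i$ over $\mathbb Z$. There is an absolute constant $C_0\ge 2$ such that it has at most $L=n^{C_0}$ nonconstant irreducible factors, each of size at most $L$. It suffices to prove, for each such factor $G$, that
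$$\Pr\big(G(b,\rho_b)=0\big)\le n^{-10}/L. \tag{14}$$

**Case 1: $\deg_UG=0$.** At most $L$ values of $b$ occur, and (14) follows from (P1).

**Case 2: $\deg_UG\ge2$.** Fix $s$. The polynomial $G(sT,U)$ is irreducible over $\mathbb Q$ and has size at most $L^2$. By Lemma 7 and (P2), the probability in (14) is
$$\ll L^{O(1)}(\log n)^JY^{-1/2}.$$
The exponent of $L$ is absolute and $Y=n^{\delta J}$. So (14) holds when $J$ is large.

**Case 3: $\deg_UG=1$.** Write $G=G_1(B)U-G_0(B)$, where $G_0$ and $G_1$ have no common root. Define
$$E=\frac{G_0(B)+WG_1(B)}{G_0(B)-WG_1(B)}\in\mathbb Q(V)^\times,\qquad \tau=E+E^{-1}=\frac{2(G_0^2+\Delta G_1^2)}{G_0^2-\Delta G_1^2}\in\mathbb Q(B).$$

Suppose $G(b,\rho_b)=0$. Then $G_1(b)\ne0$, and the displayed denominator of $\tau$ is nonzero at $b$ because $\Delta(b)$ is not a square. Moreover
$$z_b=E(v_b),\qquad \tau(b)=z_b+\bar z_b\in\mathbb Z .$$
If $\tau$ has a pole in $\overline{\mathbb Q}^\times$, then (14) follows from Lemma 8 with a sufficiently large absolute constant $C$.

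Otherwise $\tau$ is a Laurent polynomial in $B$. Every zero or pole of $E$ is a pole of $E+E^{-1}$, so it lies above $B=0$ or $B=\infty$. These points are $V=0,\infty,-g,-1/g$. Hence
$$E=c\,V^{j_0}x^i\bar x^{\,i'}$$
with $c\in\mathbb Q^\times$ and integer exponents. The relation $E\bar E=1$ gives $c^2(AB)^{i+i'}=1$, so $i'=-i$ and $c=\pm1$. Thus $E=\pm V^j\theta^i$ for some integer $j$.

If $G(b,\rho_b)=0$ for some $b$, then $z_b=\pm v_b^j\theta_b^i$, and this number is a unit. By Lemma 4, taking the valuation above an odd prime factor of $g$ gives $j=0$. Taking the valuation at $\mathfrak q$ then gives $i=0$. This contradicts $z_b>1$. So the event in (14) is empty. ∎

## 6. Proofs of the main results

**Proof of Theorem 2.** Fix $J$ as in Proposition 9. Call $b$ *bad* if
$$\alpha_b\le\lambda_b^2\,n^{-1/2}\gamma^{-4}.$$
To a bad $b$ attach the pair
$$(\lambda,\alpha)=\big(\lambda_b,\ n^{-6}\lfloor n^6\alpha_b\rfloor\big).$$
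Since $1\le\lambda\le3n\gamma$ and $0\le\alpha\le n^{3/2}$, at most $n^9$ pairs occur.

By Proposition 6, the points $(v_b,z_b)$ attached to one pair are zeros of a single nonzero polynomial of size at most $n^8$. By Proposition 9, the corresponding $b$ have total probability at most $n^{-10}$. Hence $b$ is bad with probability at most $1/n$.

Choose a $b$ that is not bad. By (3) and Lemma 5,
$$48R(D_b)=\alpha_b\log\theta_b>\frac{n^{3/2}\lambda_b^2}{\gamma^4}\ge\frac{n^{3/2}(\log D_b)^2}{4\gamma^6}.$$
The congruence $D_b\equiv1\pmod8$ and the bound $\log D_b\le\log\Delta(b)\le3n\gamma$ were proved in Section 2. ∎

**Proof of Theorem 1.** Choose $\delta\le1/100$ with $8\delta<\eta$. Since $\gamma\asymp n^\delta$, the fields of Theorem 2 satisfy
$$R(D)\gg n^{3/2-6\delta}(\log D)^2,\qquad\log D\ll n^{1+\delta}.$$
The first inequality shows that $R(D)\to\infty$ as $n\to\infty$. Hence infinitely many distinct fields occur, and $D\to\infty$. Since
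$$\frac{3/2-6\delta}{1+\delta}\ge\frac32-8\delta,$$
the two inequalities together give $R(D)\gg(\log D)^{7/2-8\delta}$. So $R(D)>(\log D)^{7/2-\eta}$ once $n$ is large. ∎

**Proof of Corollary 3.** Apply Theorem 1 with $\eta/2$ in place of $\eta$. The fundamental unit of $\mathbb Z[\sqrt D]$ is at least $\varepsilon_D$. It equals the product of the complete quotients in one period of $\sqrt D$, each of which is less than $2\sqrt D$. So the period has length at least $R(D)/\log(2\sqrt D)$, which gives the first claim. The second follows from the class number formula and the classical bound $L(1,\chi_D)\ll\log D$. ∎
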